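\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\Ms}{M_{\mathrm{sing}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up speeds at large mass]{The dichotomy of blow-up speeds for the critical focusing NLS at large mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
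\maketitle

\section{Introduction}

This paper concerns the $L^2$-critical focusing Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_t u+\Delta u=-|u|^{4/d}u,\qquad u(0)\in H^1(\R^d).
\end{equation}
We write $\|\cdot\|$ for the $L^2$ norm and put $q=2+\frac4d$. The mass and energy
\[
M(u)=\|u\|^2,\qquad E(u)=\tfrac12\|\nabla u\|^2-\tfrac1q\|u\|_q^q
\]
are conserved. If the lifespan $T=T(u)$ is finite, then $\|\nabla u(t)\|\gtrsim (T-t)^{-1/2}$, see \cite{Ca}. The ground state $Q$, which solves $\Delta Q-Q+Q^{1+4/d}=0$, gives the sharp constant in the inequality \cite{We}
\begin{equation}\label{GN}
\tfrac1q\|f\|_q^q\le \tfrac12\big(\|f\|/\|Q\|\big)^{4/d}\|\nabla f\|^2 .
\end{equation}
Blow-up therefore requires $M(u)\ge M(Q)$. The pseudo-conformal image of the standing wave $e^{it}Q$,
\begin{equation}\label{explicit}
(T-t)^{-\frac d2}\,e^{\frac{i}{T-t}-\frac{i|x|^2}{4(T-t)}}\,Q\Big(\frac{x}{T-t}\Big),
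\end{equation}
has exactly this mass and blows up with speed $(T-t)^{-1}$. Solutions with the much slower log-log speed were constructed by Perelman \cite{Pe}. For masses just above $M(Q)$, the two regimes are organized by the following result of Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4,Ra}. It requires a spectral property of $Q$, which is proved for $d=1$ and has been checked numerically for $d\le 10$ \cite{FMR,YRZ}.

\begin{theorem}[Merle--Rapha\"el]\label{MR}
Assume the spectral property. There is a small $\alpha>0$ such that a solution with $T<\infty$ and $M(u)<M(Q)+\alpha$ satisfies
\[
\text{either}\quad \|\nabla u(t)\|\sim\sqrt{\frac{\log|\log(T-t)|}{T-t}}\qquad\text{or}\quad \|\nabla u(t)\|\gtrsim\frac1{T-t}.
\]
The first case is stable in $H^1$ and occurs whenever $E(u)<0$. In the second case the profile left behind at time $T$ belongs to $H^1$.
\end{theorem}

The second speed is called non-generic. Bourgain and Wang \cite{BW} constructed solutions of this kind with nonzero radiation. Perelman conjectured that they fill a manifold of codimension one, and Krieger and Schlag \cite{KS} made substantial progress on this for $d=1$. Merle, Rapha\"el and Szeftel \cite{MRS1} showed that the Bourgain--Wang solutions are limits of both scattering and log-log solutions. The resulting picture is that slow blow-up is stable, that the threshold of blow-up consists of fast solutions, and that no speed occurs in between.

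These results all come from perturbing $Q$. Away from $Q$ the shape of the singularity is unknown, and new speeds do occur \cite{MaRa}. Several statements free of any mass restriction were obtained recently. Kwak and Kwon \cite{KK} excluded exactly self-similar blow-up, and proved that radial blow-up is on average no slower than log-log. Negative energy is now known to force $T<\infty$ \cite{NE}. Zhang \cite[Theorem 1.2]{Zh} proved the following conjecture of Merle and Rapha\"el.

\begin{theorem}[Zhang]\label{Zhang}
If $T<\infty$, then $u(t)$ converges weakly in $L^2$ to some $u^*$ as $t\to T$. There is a finite set $X$, the set of atoms of the limit of $|u(t)|^2dx$, such that $u(t)\to u^*$ in $L^2(\dist(x,X)>R)$ for every $R>0$.
\end{theorem}

To our knowledge, the upper bound, the gap and the stability assertion of Theorem~\ref{MR} have all remained open beyond the perturbative range. We prove versions of all three in the following two settings.

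\smallskip
\noindent{\bf (H) High dimensions:} $d\ge7$ and $\calH=H^1(\R^d)$. No symmetry is imposed.

\smallskip
\noindent{\bf (V) Vortices for the planar cubic equation:} $d=2$, and $\calH$ consists of the $H^1$ functions of the form $f(|x|)e^{im\varphi}$, where $\varphi$ is the polar angle and $m$ is a fixed integer with $|m|\ge3$. Here $Q$ denotes a vortex soliton of least mass in $\calH$, so that \eqref{GN} is again sharp on $\calH$.
\smallskip

In setting (V), log-log solutions were constructed for $m=1$ in \cite{SZ}, where the spectral difficulties for $m\ge2$ are also discussed.

For a solution in $\calH$ with $T<\infty$, let $u^*$ be the weak $L^2$ limit at time $T$. The mass absorbed by the singularity is
\[
\Ms(u):=M(u)-M(u^*)=\lim_{t\to T}\|u(t)-u^*\|^2 .
\]

\begin{defi}\label{fast}
A solution with $T<\infty$ is \emph{fast} if $u^*\in H^1$, if
\begin{equation}\label{fastrate}
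\liminf_{t\to T}\,(T-t)\|\nabla u(t)\|>0,
\end{equation}
and if there are a finite set $X$ and a constant $C$ such that
\begin{equation}\label{cone}
\limsup_{t\to T}\|u(t)-u^*\|_{L^2(\dist(x,X)>K(T-t))}\le C/K\qquad\text{for all }K\ge1 .
\end{equation}
\end{defi}

Thus the entire singular part of a fast solution contracts at least as quickly as \eqref{explicit}. We can now state our results. The exponent $A$ in them depends only on $d$.

\begin{theorem}\label{Main1}
Assume (H) or (V). Let $u$ be a solution in $\calH$ with $T<\infty$ and $\Ms(u)<2M(Q)$. Then exactly one of the following holds:
\begin{itemize}
\item[(i)] $\displaystyle \|\nabla u(t)\|\le\frac{|\log(T-t)|^{A}}{\sqrt{T-t}}$ for all $t$ close to $T$;
\item[(ii)] $u$ is fast.
\end{itemize}
The data for which $T<\infty$, $\Ms<2M(Q)$ and (i) holds form an open subset of $\calH$, on which $T$ is continuous. If $M(u)<2M(Q)$ and $E(u)\le0$, then (i) holds.
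\end{theorem}

\begin{theorem}\label{Main2}
Assume (H) or (V). Let $u$ be a solution in $\calH$ of arbitrary mass with $T<\infty$, and suppose that $u$ is not fast. Then its blow-up is stable: $T(u_n)\to T$ whenever $u_n(0)\to u(0)$ in $\calH$. Moreover, the singularity has almost self-similar size, in the sense that for every finite set $X$
\begin{equation}\label{outer}
\liminf_{t\to T}\int_{\dist(x,X)>\frac{\sqrt{T-t}}{|\log(T-t)|^{A}}}|u(t)-u^*|^2\,dx\ \ge\ M(Q).
\end{equation}
In particular, every blow-up solution whose datum lies on the boundary of the set of global solutions, or of scattering solutions, is fast.
\end{theorem}

\noindent{\bf Remarks.} (1) Theorem~\ref{Main1} applies to every blow-up solution of mass below $2M(Q)$, and excludes all speeds $(T-t)^{-\nu}$ with $\frac12<\nu<1$ for them. By \cite{NE}, or by \cite{Gl} for finite variance, every negative energy solution in this range blows up. Its speed is therefore $(T-t)^{-1/2+o(1)}$. The number $2M(Q)$ is the least mass which can support two bubbles.

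(2) We use no spectral property and no information on the shape of the singularity. Theorem~\ref{Zhang} is needed only for the stability assertion of Theorem~\ref{Main2}.

(3) We obtain a power of the logarithm in (i), not the log-log law. We do not prove that fast solutions are unstable or that they form a manifold. The method does not cover general data for $d\le6$, and so it does not cover the equation of \cite{KS}. The reason appears in Stage B below.
\smallskip

The proof has four stages.
\smallskip

\noindent{\bf Stage A: Concavity of a truncated variance.} Suppose that the solution is concentrated near finitely many points, up to a remainder of subcritical mass. Its truncated variance is then essentially concave, and the exterior kinetic energy makes it more so. A nonnegative concave function cannot decrease quickly if it survives for a long time. Survival thus bounds both the variance and the exterior energy \emph{in the past}. The truncated virial identity goes back to \cite{OT}, and positivity of the variance was used to bound supercritical blow-up rates in \cite{MRS2}. The nonradial truncation error is handled by a time-subdivision argument of the kind introduced in \cite{Zh}.
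\smallskip

\noindent{\bf Stage B: Removing the low frequencies.} The errors in Stage A are as large as the quantity being estimated. We therefore apply the identity to the high frequencies only, in the spirit of the frequency-localized Morawetz estimates of \cite{CKSTT,Do}. One must then show that an unknown concentrated core couples weakly to long waves. At worst the core acts as a point source, with tail $|x|^{2-d}$ in (H) and $|x|^{-|m|}$ in (V). These tails have finite variance exactly when $d\ge7$, respectively $|m|\ge3$, and in this range the coupling is superlinear in the variance. High dimension is used for a related purpose in \cite{Ta}.
\smallskip

\noindent{\bf Stage C: Iterating towards larger scales.} We pass from one scale to a much larger one at an earlier time, while the ratio of the variance to the remaining lifespan grows only by a factor $1+O(1/N)$. The parameter $N$ is varied so that these factors have a bounded product.
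\smallskip

\noindent{\bf Stage D: Rigidity.} It follows that a concentration at scale $\lambda$ can survive for a time $\lambda^2|\log\lambda|^A$, as $\lambda\to0$, only near a fast solution. Applied to $u$ itself this gives the gap. Applied to perturbations of $u$ it gives stability.

\section{Background material on the virial identity.}

Put $p=1+\frac4d$, $\gamma=\frac2d$ and $F(u)=|u|^{p-1}u$. We use the standard local theory \cite{Ca}, in particular continuous dependence in $H^1$, lower semicontinuity of $T$, and the fact that $\nabla u\in L^q_{t,x}$ on compact time intervals.

Throughout, $X$ is a finite set, and
\[
\rho(x)=\dist(x,X),\qquad \rho_1=\min(\rho,1).
\]
We call $X$ \emph{$R$-separated} if its points are at least $10R$ apart. In (V) we always have $X=\{0\}$, and the functions $f,g,u,\dots$ have winding number $m$. The letter $g$ denotes a function in $C_c^\infty\cap\calH$, and
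\[
E_0:=\max(E(u),0)+\|\nabla g\|^2 .
\]
Constants may depend on $d$, $m$, upper bounds for $\#X$, $\|u\|$, $\|g\|$, and a positive lower bound for $\|Q\|-\theta$ when a parameter $\theta<\|Q\|$ is present.

\subsection{Static estimates.}
Sobolev's inequality in (H), and the bound $|f|\le\rho|\nabla f|$ in (V), give
\begin{equation}\label{Hardy}
\|f\|_{L^2(\rho<R)}\lesssim R\|\nabla f\| .
\end{equation}
In (V) we also have $\|f\|_{L^\infty(\rho\ge r)}\lesssim\|\nabla f\|_{L^2(\rho>r)}$ for all $r\ge0$.

If $X$ is $r$-separated and $f\in\calH$, there is $f_1\in\calH$ with
\begin{equation}\label{extension}
f_1=f\ \text{ on }\{\rho>r\},\qquad \|\nabla f_1\|\lesssim\|\nabla f\|_{L^2(\rho>r)} .
\end{equation}
In (H), subtract the mean of $f$ on each component of $\{r<\rho<2r\}$, use Poincar\'e's inequality, extend to the ball, and add the mean back. In (V), take the harmonic extension.

We have $\|f\|_q^q\le(1+\epsilon)\|f-g\|_q^q+C_\epsilon\|g\|_q^q$. Applying \eqref{GN} to both terms gives
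\begin{equation}\label{coercive}
\|f-g\|\le\theta<\|Q\|\quad\Longrightarrow\quad E(f)\ge c\|\nabla f\|^2-C\|\nabla g\|^2 .
\end{equation}
Smoothness of $g$ is not needed here.

\begin{lemma}\label{concentration}
Let $f_n\in\calH$ have bounded mass and energy, and suppose $\nu_n:=\|\nabla f_n\|^{-1}\to0$. For every $\epsilon>0$ there are $K$ and points $x_n$ such that, along a subsequence,
\[
\int_{|x-x_n|<K\nu_n}|f_n|^2\ge M(Q)-\epsilon .
\]
In (V) one may take $x_n=0$.
\end{lemma}

\begin{proof}
In (H) this is the standard consequence of \cite[Theorem 1.1]{HK}. In (V), a subsequence of $\nu_nf_n(\nu_n\cdot)$ converges weakly in $H^1$ and, by radial compactness, strongly in $L^4$. The limit is nonzero and has energy $\le0$. By \eqref{GN} its mass is at least $M(Q)$.
\end{proof}

\subsection{The truncated identity.}
For a real weight $\psi$ with four bounded derivatives put
\begin{align*}
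D_\psi(f)&=2\Im\int\bar f\,\nabla\psi\cdot\nabla f,\\
\calQ_\psi(f)&=4\int\partial_{jk}\psi\,\Re(\partial_j\bar f\,\partial_kf)-\frac{8}{dq}\int\Delta\psi\,|f|^q-\int\Delta^2\psi\,|f|^2 .
\end{align*}
If $\psi$ is bounded, solutions of \eqref{NLS} satisfy $\frac d{dt}\int\psi|u|^2=D_\psi(u)$ and $\frac d{dt}D_\psi(u)=\calQ_\psi(u)$. Formally $\calQ_{|x|^2}=16E$. Define
\[
\Lambda(t)=1\ \text{ in (H)},\qquad \Lambda(t)=1+\|\rho_1u(t)\|_\infty\ \text{ in (V)}.
\]

\begin{lemma}\label{weak}
With constants depending also on an upper bound for $E(u)$, we have $\int_I\Lambda\,dt\lesssim|I|^{1/2}+|I|$ on every interval of existence, and
\begin{equation}\label{holder}
|\la u(t)-u(s),f\ra|\lesssim|t-s|^{1/2}\|\nabla f\|_{H^2}\qquad\text{for }|t-s|\le2,\ f\in H^3 .
\end{equation}
\end{lemma}

\begin{proof}
In (H), use the equation together with $\|F(u)\|_{2d/(d+4)}=\|u\|^p$ and $\|f\|_{2d/(d-4)}\lesssim\|\Delta f\|$.

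In (V), take $\psi=1-e^{-\rho^2}$ and put $H_1=\int\psi|\nabla u|^2$. Integrating $\partial_\rho(\psi|u|^2)$ gives $\|\psi|u|^2\|_\infty\lesssim1+H_1^{1/2}$. Since $2\,\mathrm{Id}-\nabla^2\psi\ge2\psi\,\mathrm{Id}$ and $4-\Delta\psi\lesssim\psi$, we obtain
\[
\calQ_\psi(u)\le16E(u)-8H_1+C(1+H_1^{1/2})\le C-4H_1 .
\]
Multiply by $(t-t_1)(t_2-t)$ and integrate by parts over $I=[t_1,t_2]$. This gives $\int_I(t-t_1)(t_2-t)H_1\,dt\lesssim|I|+|I|^3$. As $\Lambda\lesssim1+H_1^{1/4}$, H\"older's inequality yields the first claim. The second follows because $|\la F(u),f\ra|\lesssim\Lambda\|f/\rho_1\|_\infty\lesssim\Lambda\|\nabla f\|_{H^2}$.
\end{proof}

In particular $u(t)\to u^*$ in $H^{-3}$, so the existence of $u^*$ does not rely on Theorem~\ref{Zhang}. Lemma~\ref{concentration} shows that $\Ms(u)>0$.

For the rest of this section and in the next, $X$ is $1$-separated. Fix a nondecreasing $C^{10}$ function $h=h(\rho)$ with
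\[
h=0\ \text{ on }[0,1],\qquad h=(\rho-1)^{100}\ \text{ on }[1,\tfrac32],\qquad h=1\ \text{ on }[2,\infty),
\]
and set
\[
\phi=\int_0^\rho2\sigma(1-h(\sigma))\,d\sigma,\qquad w=(\rho-1)^{97}\mathbf 1_{\{1<\rho<2\}},\qquad H(f)=\int h|\nabla f|^2 .
\]
Then $\rho_1^2\le\phi\le\min(\rho^2,4)$, and $\rho^2\le\phi+Cw$ on $\{\rho<2\}$. Furthermore,
\begin{gather*}
2\,\mathrm{Id}-\nabla^2\phi\ge2h\,\mathrm{Id},\qquad 2d-\Delta\phi=2dh+2\rho h'=2d\,h^{q/2}+O(w),\\
|\Delta^2\phi|\lesssim w,\qquad \|\nabla(h^{1/2}f)\|^2=H(f)+O\Big(\int w|f|^2\Big).
\end{gather*}
It follows that
\[
\calQ_\phi(f)\le16E(f)-16E(h^{1/2}f)+C\int w\,(|f|^2+|f|^q).
\]
Now apply \eqref{coercive} to $h^{1/2}f$ and $h^{1/2}g$, and use \eqref{Hardy}. If $\|f-g\|_{L^2(\rho>1)}\le\theta<\|Q\|$, we get
\begin{equation}\label{virial}
\calQ_\phi(f)\le16E(f)+C\|\nabla g\|^2-cH(f)+C\int w\,(|f|^2+|f|^q).
\end{equation}
The next lemma controls the last term. It is a quantitative variant of \cite[Lemma 2.2 and Proposition 2.3]{Zh}.

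\begin{lemma}\label{pressure}
There is $\mu_0>0$ such that, if $\sup_{t\in I}\|u(t)\|_{L^2(1<\rho<3)}^2\le\mu\le\mu_0$ on a compact interval $I$, then
\[
\int_I\int w|u|^q\,dx\,dt\lesssim\mu^{\gamma}\Big(\mu(1+|I|)+\int_IH(u)\,dt\Big).
\]
\end{lemma}

\begin{proof}
In (V), integrating $\partial_\rho(w|u|^2)$ over $(1,2)$ gives $\|w|u|^2\|_\infty\lesssim\mu+H(u)$. Hence $\int w|u|^4\lesssim\mu(\mu+H(u))$ at each time.

In (H), for $j\ge0$ let $\chi_j$ be a standard cutoff which equals one for $2^{-j-1}\le\rho-1\le2^{-j}$ and is supported in $2^{-j-2}<\rho-1<2^{-j+1}$. Then $u_j=\chi_ju$ solves
\[
(i\partial_t+\Delta)u_j=-|u|^{4/d}u_j+G_j,\qquad \|G_j\|\lesssim2^{51j}\big(H(u)^{1/2}+\mu^{1/2}\big).
\]
Divide $I$ into at most $1+\mu^{-1/2}\|G_j\|_{L^1_IL^2}$ intervals, on each of which $\|G_j\|_{L^1L^2}\le\mu^{1/2}$. Let $2^*=\frac{2d}{d-2}$. On each such interval the endpoint Strichartz estimate \cite{KT} gives
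\[
\|u_j\|_{L^2L^{2^*}}\lesssim\mu^{1/2}+\mu^\gamma\|u_j\|_{L^2L^{2^*}},
\]
and the last term can be absorbed. Summing over the intervals, we find
\[
\int_I\int\chi_j^2|u|^q\le\mu^\gamma\|u_j\|^2_{L^2_IL^{2^*}}\lesssim\mu^\gamma\Big(\mu+2^{51j}\int_I\big(\mu+H(u)\big)\,dt\Big).
\]
Multiply by $2^{-97j}$ and sum in $j$.
\end{proof}

\subsection{Almost concave functions.}

\begin{lemma}\label{concave}
Let $a,b>0$ and $\kappa,\epsilon\ge0$. Let $\calV\ge0$, $\calG\ge0$ and $D$ be continuous on $[-a,b]$. Put
\[
\Phi(s)=(\calV(0)+\epsilon)\Big(1+\frac sb\Big)+\kappa s(s+b)+\epsilon s .
\]
Suppose $B>\Phi(a)$, and let $J$ be the component of $\{\calV\le B\}$ containing $0$. Assume that for all $t_1\le t_2$ in $J$
\begin{equation}\label{almost}
\begin{gathered}
\Big|\calV(t_2)-\calV(t_1)-\int_{t_1}^{t_2}D\,dt\Big|\le\epsilon,\\
D(t_2)-D(t_1)+\int_{t_1}^{t_2}\calG\,dt\le\kappa(t_2-t_1)+\epsilon .
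\end{gathered}
\end{equation}
Then $[-a,0]\subset J$, and
\[
\calV(-s)+\int_{-s}^0(s+t)\,\calG(t)\,dt\le\Phi(s)\qquad\text{for }0\le s\le a .
\]
\end{lemma}

\begin{proof}
Let $b'>0$ be the right endpoint of $J$. If $b'=b$, then $\int_0^bD\ge-\calV(0)-\epsilon$. If $b'<b$, then $\calV(b')=B$ and $\int_0^{b'}D>0$. In both cases some $t_2\in[0,b']$ has $D(t_2)\ge-(\calV(0)+\epsilon)/b$. Hence, for $t_1\le0$ in $J$,
\[
-D(t_1)+\int_{t_1}^0\calG\,dt\le\frac{\calV(0)+\epsilon}{b}+\kappa(b+|t_1|)+\epsilon .
\]
Integration over $t_1\in[-s,0]$ gives the stated bound whenever $-s\in J$. Since $\Phi(s)<B$, the left endpoint of $J$ must be $-a$.
\end{proof}

\section{Setting up the equations}

\subsection{The splitting into core and radiation.}
Let $\zeta\ge0$ be smooth, radial, supported in $\{|x|\le\frac12\}$, and of integral one. For large $N$ let $S$ be convolution with $N^d\zeta(N\cdot)$, and let $P=S^2$. The symbol of $P$ takes values in $[0,1]$. We decompose
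\[
u=v+z,\qquad z=Pu,
\]
and introduce
\[
\calV=\int\phi|v|^2,\qquad D=D_\phi(v),\qquad Z=\|\nabla Su\|,\qquad \omega^2=\calV+Z^2 .
\]
Note that $\|\nabla z\|\le Z$. In the notation $N^{O(1)}$, the exponent depends only on $d$. We begin with two linear facts.

\begin{lemma}\label{linear}
If $f$ is supported in $\{\rho\le N^{-2}\}$, then $N\|Sf\|+\|\nabla Sf\|\lesssim\|\rho f\|$. Moreover,
\begin{equation}\label{layer}
\int w|v|^2\le N^{-32}\calV+CN^{-1}H(u).
\end{equation}
\end{lemma}

\begin{proof}
In (H), Young's inequality and Cauchy--Schwarz give
\[
N\|Sf\|+\|\nabla Sf\|\lesssim N^{1+d/2}\|f\|_1\lesssim N^{3-d/2}\|\rho f\| .
\]
In (V) the moments of $f$ of order at most two vanish. Taylor expansion of the kernel then gives the bound $N^5\|\rho^3f\|_1\lesssim N^{-1}\|\rho f\|$.

Where $\rho-1\le N^{-1/3}$ we have $w\le N^{-32}\phi$. Elsewhere $w(x)\lesssim Nh(x-y)$ for all $|y|\le1/N$. By the fundamental theorem of calculus, $|v(x)|^2$ is at most $N^{-2}$ times the average of $|\nabla u(x-y)|^2$ with respect to a fixed probability measure on $\{|y|\le1/N\}$. This proves \eqref{layer}.
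\end{proof}

The following lemma carries out Stage B. The gradient of $v$ does not appear in it.

\begin{lemma}\label{decoupling}
Let $\omega\le1$. For a suitable $\calN=N^{O(1)}\Lambda\,\omega^{1+\gamma}$ we have $\|SF(u)\|_{H^1}\lesssim\calN$ and
\begin{multline}\label{errors}
\int\big(|v|^p|z|+|v||z|^p\big)\\
+\int_{\rho<2}\Big(|z|^q+\rho|u|^p|\nabla z|+|v|\big(|PF(u)|+|\nabla PF(u)|\big)\Big)\lesssim\omega\calN .
\end{multline}
\end{lemma}

\begin{proof}
{\it Setting (H).} We have $\|v\|_{L^2(\rho>2)}+\|v\|_{L^1(\rho<2)}\lesssim\omega$. Write
\[
|v|^p=(\rho|v|)^{1+\gamma}\,|v|^\gamma\,\rho^{-1-\gamma}
\]
and apply H\"older's inequality with exponents $\frac2{1+\gamma}$, $\frac2\gamma$, $\frac2{1-2\gamma}$. The last factor requires local integrability of $\rho^{-2(d+2)/(d-4)}$, which holds because $d\ge7$. Thus
\[
\int_{\rho<2}|v|^p\lesssim\omega^{1+\gamma},\qquad \big\||v|^p\big\|_{L^{2/p}(\rho>2)}\lesssim\omega^p .
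\]
Since $z=S(Su)$ and $\|Su\|_{2^*}\lesssim Z$, we also have
\[
\|z\|_s+\|\nabla z\|_s\lesssim N^{O(1)}\omega\qquad\text{for }2^*\le s\le\infty .
\]
This range contains $2p$ and the exponent $\frac{2d}{d-4}$ dual to $2/p$. As $1<2/p<2$, it follows that $\|F(u)\|_{L^1+L^2}\lesssim N^{O(1)}\omega^{1+\gamma}$. Young's inequality now bounds $SF(u)$ in $H^1$ and $PF(u)$ in $W^{1,\infty}$. Each term in \eqref{errors} is then estimated by H\"older's inequality.

{\it Setting (V).} A smooth function of winding number $m$ vanishes to third order at the origin. Hence
\begin{equation}\label{vanish}
|Sf|+|\Delta Sf|+\rho_1|\nabla Sf|\lesssim N^{O(1)}\rho_1^3\,\|f\|_{L^2+L^\infty}.
\end{equation}
Since $\|Su\|_\infty\lesssim Z$, we get $\|z\|_\infty\lesssim\omega$ and $|z|+\rho_1|\nabla z|\lesssim N^{O(1)}\rho_1^3\,\omega$. Also,
\[
\int\rho_1^3|v|^3\le\|\rho_1v\|_\infty\calV\lesssim\Lambda\omega^2,\qquad \big\||z|^3\big\|\le\|z\|_\infty^2\|z\|\lesssim\omega^2 .
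\]
Put $f=SF(u)$. These bounds and \eqref{vanish} give
\[
\|f\|_{H^1}^2=\la F(u),(1-\Delta)Sf\ra\lesssim N^{O(1)}\Lambda\omega^2\|f\| ,
\]
which is the first claim, as $\gamma=1$. By \eqref{vanish} again,
\[
|PF(u)|+\rho_1|\nabla PF(u)|\lesssim N^{O(1)}\Lambda\omega^2\rho_1^3 .
\]
Finally $\int|v||z|^3\le\|\rho_1v\|\,\|z/\rho_1\|_\infty\|z\|_\infty\|z\|\lesssim N^{O(1)}\omega^3$. The other terms in \eqref{errors} follow directly from the preceding bounds.
\end{proof}

\subsection{The equations for the variance and the radiation.}

\begin{proposition}\label{equations}
Let $N$ be large. At almost every time at which $\omega\le\min(1,\|Q\|/2)$,
\begin{equation}\label{first}
|Z'|\lesssim\calN,\qquad\|\partial_tz\|\lesssim NZ+\calN,\qquad|\calV'-D|\lesssim\omega\calN .
\end{equation}
If in addition $\|z-g\|\le\theta<\|Q\|$, then
\begin{equation}\label{second}
D'+c\big(H(u)+Z^2\big)\le C\Big(E_0+N^{-32}\calV+\omega\calN+\int w|u|^q\Big).
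\end{equation}
\end{proposition}

\begin{proof}
The first two bounds follow by applying $S$ and $P$ to \eqref{NLS}. The core solves
\[
i\partial_tv+\Delta v+F(v)=\calR:=F(v)-F(u)+PF(u).
\]
Locally in time $\calR\in L^{q'}_{t,x}$ and $v,\nabla v\in L^q_{t,x}$. Mollification therefore shows that $\calV$ and $D$ are absolutely continuous, with
\[
\calV'=D+2\Im\int\phi\,\bar v\,\calR,\qquad
D'=\calQ_\phi(v)+2\Re\int\bar\calR\,(2\nabla\phi\cdot\nabla v+v\Delta\phi).
\]

We claim that both integrals are $O(\omega\calN)$. For the contribution of $F(v)-F(u)$ we use
\begin{gather*}
|v|\,|F(v)-F(u)|+\big||u|^q-|v|^q-|z|^q\big|\lesssim|v|^p|z|+|v||z|^p,\\
\Re\big(\overline{(F(v)-F(u))}\,\nabla v\big)=\tfrac1q\nabla\big(|v|^q-|u|^q\big)+\Re\big(\overline{F(u)}\,\nabla z\big),
\end{gather*}
and integrate the exact derivative by parts. Since $|\nabla\phi|\le2\rho\mathbf 1_{\{\rho<2\}}$, all resulting terms occur in \eqref{errors}. The contribution of $PF(u)$ to $\calV'$ is at most $2\|\phi v\|\,\|PF(u)\|\lesssim\omega\calN$. In its contribution to $D'$ we move the derivative off $v$ and use \eqref{errors} again. This proves the claim, and hence \eqref{first}.

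If $\pi$ is the symbol of $P$, then $1-(1-\pi)^2\ge\pi$. Thus $\|\nabla u\|^2-\|\nabla v\|^2\ge Z^2$. By \eqref{errors} and \eqref{coercive},
\begin{align*}
E(v)&\le E(u)-E(z)-\tfrac12\big(Z^2-\|\nabla z\|^2\big)+C\omega\calN\\
&\le CE_0-cZ^2+C\omega\calN .
\end{align*}
Since $\|v\|_{L^2(\rho>1)}\le\|Q\|/2$, we may apply \eqref{virial} to $v$, with $0$ in place of $g$. We then use \eqref{layer}, the bound $\int w|v|^q\lesssim\int w|u|^q+\omega\calN$, and $H(u)\le2H(v)+2Z^2$. For large $N$ the term $CN^{-1}H(u)$ is absorbed, and \eqref{second} follows.
\end{proof}

\section{The iterative step.}

\subsection{Deducing Theorems \ref{Main1} and \ref{Main2} from a rigidity theorem.}

\begin{theorem}\label{rigidity}
Assume (H) or (V). There is $A=A(d)\ge2$ with the following property. Let $T=T(u)<\infty$, let $u_n(0)\to u(0)$ in $\calH$, and let $\bar t_n\to T$ and $\lambda_n\to0$. Let $X_n$ be sets of a fixed finite cardinality, whose points have mutual distances bounded below uniformly in $n$. Suppose that for some $g\in C_c^\infty\cap\calH$ and $\theta<\|Q\|$
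\begin{equation}\label{hyp}
T(u_n)\ge\bar t_n+\lambda_n^2|\log\lambda_n|^A,\qquad\|u_n(\bar t_n)-g\|_{L^2(\dist(x,X_n)>\lambda_n)}\le\theta .
\end{equation}
Then $u$ is fast. If $g=0$, then also $E(u)>0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Main1}]
Let $\Ms(u)<2M(Q)$. We claim that $u$ is fast as soon as there are $u_n(0)\to u(0)$ and $\bar t_n\to T$ with
\begin{equation}\label{survive}
\nu_n:=\|\nabla u_n(\bar t_n)\|^{-1}\to0,\qquad T(u_n)-\bar t_n\ge\nu_n^2|\log\nu_n|^{A+1}.
\end{equation}
Indeed, \eqref{holder} and continuous dependence give $u_n(\bar t_n)\rightharpoonup u^*$ in $L^2$. Hence $\|u_n(\bar t_n)-u^*\|^2\to\Ms(u)$. By Lemma~\ref{concentration}, along a subsequence
\[
\int_{|x-x_n|>K\nu_n}|u_n(\bar t_n)-u^*|^2\le\Ms(u)-M(Q)+2\epsilon<M(Q)
\]
if $\epsilon$ is small. So \eqref{hyp} holds for large $n$, with $\lambda_n=K\nu_n$, $X_n=\{x_n\}$, and $g$ close to $u^*$ in $L^2$. This proves the claim.

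Suppose that $u$ is not fast. Taking $u_n=u$, we find that $\nu(t)=\|\nabla u(t)\|^{-1}$ satisfies $T-t<\nu^2|\log\nu|^{A+1}$ for $t$ near $T$. The right side is increasing for small $\nu$, so (i) follows. Clearly (i) and (ii) exclude each other.

Still assuming that $u$ is not fast, let $u_n(0)\to u(0)$. Suppose that $T(u_n)\ge T+\delta$ along a subsequence, for some $\delta>0$. Let $\bar t_n\uparrow T$ so slowly that $u_n(\bar t_n)-u(\bar t_n)\to0$ in $H^1$. Then \eqref{survive} holds, a contradiction. By lower semicontinuity, $T(u_n)\to T$.

Now \eqref{holder} gives $u_n^*\rightharpoonup u^*$, and so $\Ms(u_n)<2M(Q)$ for large $n$. If infinitely many $u_n$ were fast, then by \eqref{fastrate} we could choose $\bar t_n$ so close to $T(u_n)$ that \eqref{survive} holds. Hence $u_n$ satisfies (i) for large $n$, which proves openness.

Finally, let $u$ be fast with $M(u)<2M(Q)$. Then \eqref{survive} holds with $u_n=u$, and Lemma~\ref{concentration} gives \eqref{hyp} with $g=0$. Therefore $E(u)>0$.
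\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main2}]
Let $X$ be the set in Theorem~\ref{Zhang}. In (V) it is rotation invariant, so $X=\{0\}$. Suppose that $u_n(0)\to u(0)$ and $T(u_n)\ge T+\delta$. Choose $\bar t_n\uparrow T$ so slowly that $u_n(\bar t_n)-u(\bar t_n)\to0$ in $L^2$. Then choose $\lambda_n\to0$ so slowly that $\|u(\bar t_n)-u^*\|_{L^2(\rho>\lambda_n)}\to0$. Now \eqref{hyp} holds with $g$ close to $u^*$, so $u$ is fast, contrary to assumption. Thus $T(u_n)\to T$.

If \eqref{outer} fails for some $X$ along a sequence $\bar t_n\to T$, then \eqref{hyp} holds with $u_n=u$, with $g$ close to $u^*$, and with
\[
\lambda_n=\sqrt{T-\bar t_n}\,|\log(T-\bar t_n)|^{-A}.
\]
In (V) we may first replace $X$ by $\{0\}$, because $|u-u^*|$ is radial and so has vanishing mass in shrinking balls about other points. This is again a contradiction.
\end{proof}

\subsection{Deducing the rigidity theorem from a priori estimates.}
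We need two estimates, both proved in Section~\ref{core}. The first starts the iteration. It shows that if a concentration survives, then at a slightly larger scale the remainder has small kinetic energy, although its mass need not be small.

\begin{proposition}\label{entry}
Given $\theta<\theta'<\|Q\|$ and $\eta>0$, there is $L$ such that the following holds for all $\lambda$ sufficiently small in terms of these parameters, $g$, and an upper bound for $E(u)$. Let $u$ be defined for $|t-\bar t|\le L^2\lambda^2$, let $X$ be $L\lambda$-separated, and assume $\|u(\bar t)-g\|_{L^2(\rho>\lambda)}\le\theta$. Then there are $r\in[\lambda,L\lambda]$ and $t_0\in[\bar t-r^2,\bar t]$ such that
\[
r^{-2}\int_{\rho<r}\rho^2|u(t_0)|^2+r^2\int_{\rho>r}|\nabla u(t_0)|^2\le\eta,\qquad\|u(t_0)-g\|_{L^2(\rho>r)}\le\theta' .
\]
\end{proposition}

We say that $\calS(t,r,N,V,\theta)$ holds if
\begin{gather*}
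\int_{\rho<r}\rho^2|u(t)|^2\le V,\qquad (N^2r)^4\int_{\rho>r}|\nabla u(t)|^2\le V,\\
\|u(t)-g\|_{L^2(\rho>r)}\le\theta .
\end{gather*}
The second estimate propagates this condition.

\begin{proposition}\label{step}
There is $A_0=A_0(d)$, and for each $\bar\theta<\|Q\|$ there are $N_*$ and $C_0$, with the following property. Let $N\ge N_*$, $\theta\le\bar\theta$, $V>0$, $R=N^2r$ and $\tau\ge R^2$. Let $u$ be defined on $[t_0-N^5R^2,t_0+\tau]$, and let $X$ be $R$-separated. Assume $\calS(t_0,r,N,V,\theta)$ and
\begin{equation}\label{small}
V/R^2+E_0R^2\le N^{-A_0}.
\end{equation}
Put
\[
W(s)=(\tau+s)\Big[\Big(1+\frac{C_0}N\Big)\frac V\tau+C_0E_0\,(s+R^2)\Big].
\]
Then there is $s_*\in[\frac14N^5R^2,\frac12N^5R^2]$ such that
\[
\calS\big(t_0-s_*,\,2R,\,2N,\,W(s_*),\,\theta+N^{-1}\big)
\]
holds. Moreover, for $0\le s\le s_*$ we can write $u(t_0-s)=v+z$ with
\begin{equation}\label{split}
\int\min(\rho,R)^2|v|^2\le W(s),\qquad\|\nabla z\|^2\le C_0\frac{W(s_*)}{s_*^2},\qquad\|z\|\le\|u\| .
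\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{rigidity}]
Put $A=2A_0+12$ and fix $\theta<\theta'<\bar\theta<\|Q\|$. We choose, in this order and independently of $n$, a large $k_0$, a small $\eta$, and a large $\ell_*\ge k_0$. We work with $u_n$ and $X_n$ for large $n$, and omit the index $n$ from the parameters.

{\it The iteration.} Apply Proposition~\ref{entry} at time $\bar t_n$, with $\eta k_0^{-16}$ in place of $\eta$. This gives a time $t_0$ and a radius $r_0\in[\lambda_n,L\lambda_n]$. Define
\[
\ell_k=|\log r_k|,\qquad N_k=\min(k+k_0,\ell_k)^2,\qquad R_k=N_k^2r_k,\qquad r_{k+1}=2R_k,
\]
and set
\[
V_0=\eta r_0^2,\qquad\tau_0=r_0^2\ell_0^{A-1},\qquad\theta_0=\theta' .
\]
For large $n$ we have $N_0=k_0^2$, so $\calS(t_0,r_0,N_0,V_0,\theta_0)$ holds. Also $t_0+\tau_0<T(u_n)$ by \eqref{hyp}.

As long as $\ell_k\ge\ell_*$, we apply Proposition~\ref{step} to $\calS(t_k,r_k,N_k,V_k,\theta_k)$ with $\tau=\tau_k$. Writing $s_k$ for the resulting $s_*$, we put
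\[
t_{k+1}=t_k-s_k,\quad\tau_{k+1}=\tau_k+s_k,\quad V_{k+1}=W(s_k),\quad\theta_{k+1}=\theta_k+N_k^{-1}.
\]
Note that $t_k+\tau_k$ does not depend on $k$. For every step already performed,
\[
\tfrac12\ell_k\le\ell_{k+1}\le\ell_k-1,\qquad\tfrac14N_k\le N_{k+1}\le2N_k,\qquad s_k\sim N_k^9r_k^2\sim N_k^5r_{k+1}^2 .
\]
Since $k_0$ is large, this implies
\begin{equation}\label{geometric}
s_k\ge R_{k+1}^2,\qquad s_k\ge2s_{k-1},\qquad t_0-t_{k+1}\le2s_k\lesssim\ell_{k+1}^{10}r_{k+1}^2 .
\end{equation}
Furthermore,
\[
\sum_kN_k^{-1}\le\sum_k(k+k_0)^{-2}+\sum_k\ell_k^{-2}\le4/k_0 .
\]
Hence $\theta_k\le\bar\theta$ and $\prod(1+C_0/N_k)\le2$. The definition of $W$ now gives
\begin{equation}\label{ratio}
V_k/\tau_k\le2\beta+4C_0E_0\,(t_0-t_k),\qquad\beta:=V_0/\tau_0=\eta\,\ell_0^{1-A}.
\end{equation}

We verify the remaining hypotheses of Proposition~\ref{step} at a stage $k$ with $\ell_k\ge\ell_*$. The condition $\calS$ is inherited because $N_k\le2N_{k-1}$. The bound $\tau_k\ge R_k^2$ is clear for $k=0$, and follows from \eqref{geometric} for $k\ge1$. If $\ell_*$ is large, then $X_n$ is $R_k$-separated and $t_k-N_k^5R_k^2>0$.

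It remains to check \eqref{small}. The function $r^2|\log r|^{A-1}$ is increasing for small $r$, so $\tau_k\lesssim r_k^2\ell_k^A$. By \eqref{geometric} and \eqref{ratio},
\begin{align*}
\frac{V_k}{R_k^2}+E_0R_k^2
&\le\frac{2V_0}{r_k^2}+\frac{2\beta(t_0-t_k)}{r_k^2}+CE_0\frac{\tau_k^2}{r_k^2}\\
&\le2\eta\,4^{-k}+C\ell_k^{11-A}+CE_0\,r_k^2\ell_k^{2A}.
\end{align*}
For small $\eta$, the first term is at most $\frac12(k+k_0)^{-2A_0}$ for all $k$. For large $\ell_*$, the other two add up to at most $\frac12\ell_k^{-2A_0}$. This proves \eqref{small}.

The iteration therefore continues until $\ell_k<\ell_*$. At that point $t_0-t_k\ge r_k^2\ge e^{-2\ell_*}$.

{\it Passage to the limit.} Fix $t$ with $0<T-t<e^{-2\ell_*}$. For large $n$ we have $t\in[t_{k+1},t_k]$ for some $k$. Put $\tau=t_0+\tau_0-t$, so that $\tau\to T-t$. Since $\tau_0\to0$, \eqref{geometric} gives
\[
\tau\le\tau_{k+1}\le4s_k\le2\ell_k^{10}R_k^2\le R_k^{4/3}.
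\]
Thus \eqref{split} and \eqref{ratio} yield $u_n(t)=v_n+z_n$, with $z_n$ bounded in $L^2$ and
\[
\int\min\big(\dist(x,X_n),\tau^{3/4}\big)^2|v_n|^2\lesssim\beta\tau+E_0\tau^2,\qquad\|\nabla z_n\|^2\lesssim\frac\beta\tau+E_0 .
\]
Here $\beta\to0$ as $n\to\infty$. Pass to a subsequence, independent of $t$, along which each point of $X_n$ converges or tends to infinity. Let $X$ be the set of finite limits, with $\rho=\infty$ if it is empty. Taking weak limits, we obtain $u(t)=v(t)+z(t)$ with $\|z(t)\|\le\|u\|$ and
\begin{equation}\label{limit}
\int\min\big(\rho,(T-t)^{3/4}\big)^2|v(t)|^2\lesssim E_0(T-t)^2,\qquad\|\nabla z(t)\|^2\lesssim E_0,
\end{equation}
where $E_0$ now refers to $u$. If $g=0$ and $E(u)\le0$, then $E_0=0$ and \eqref{limit} forces $u=0$, which is absurd.

By \eqref{limit},
\[
\|v(t)\|_{L^2(\rho>K(T-t))}\lesssim K^{-1}+(T-t)^{1/4}.
\]
Together with \eqref{Hardy}, this shows that $v(t)\to0$ in $H^{-1}$. Hence $z(t)\to u^*$ in $H^{-3}$. As $z(t)$ is bounded in $H^1$, we conclude that $u^*\in H^1$ and that $z(t)\to u^*$ in $L^2$. This proves \eqref{cone}.

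Since $\Ms(u)>0$, \eqref{cone} implies that $\|u(t)\|_{L^2(\rho<K(T-t))}$ stays bounded below as $t\to T$, for some large $K$. Now \eqref{Hardy} gives \eqref{fastrate}.
\end{proof}

\section{The proof of the core estimates, Propositions \ref{entry} and \ref{step}.}\label{core}

\subsection{Entering the small regime.}

\begin{proof}[Proof of Proposition~\ref{entry}]
Let $\delta>0$ be small. The regions $\{\delta R<\rho<2R/\delta\}$ with $R=\lambda\delta^{-3j-1}$, $j\ge0$, are disjoint. On one of the first $O(\delta^{-2})$ of them, $u(\bar t)-g$ has mass at most $\delta^2$. Fix that $R$, and take $L=L(\delta)$ so large that $2R/\delta\le L\lambda$. Rescale and translate so that $R=1$ and $\bar t=0$.

Let $\chi$ be a cutoff with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In this proof only, put
\[
\psi=\delta+(\phi-\delta)\chi(\delta\rho),\qquad\calV=\int\psi|u-g|^2,\qquad D=D_\psi(u),\qquad B=\delta\theta'^2 .
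\]
Thus $\psi=\phi$ for $\rho\le1/\delta$, $\psi\ge\delta$ for $\rho\ge1$, and $\psi=\delta$ for $\rho\ge2/\delta$. The choice of $R$ gives
\[
\calV(0)\le\delta\theta^2+C\delta^2 .
\]
If $\lambda$ is small enough, then by \eqref{Hardy} the rescaled functions satisfy $E_0\le\delta^2$ and $\|\nabla(\psi g)\|_{H^2}\le\delta^2$.

At any time with $\calV\le B$ we have
\begin{equation}\label{trapped}
\|u-g\|_{L^2(\rho>1)}\le\theta',\qquad\int_{\rho<3}\rho^2|u|^2\lesssim\delta .
\end{equation}
The second and fourth derivatives of $\psi-\phi$ are $O(\delta^2)$ and are supported where $h=1$. By \eqref{GN} applied to $h^{1/2}u$, it follows that $|\calQ_\psi(u)-\calQ_\phi(u)|\lesssim\delta^2(1+H(u))$. So \eqref{virial} gives, at such times,
\[
D'\le C\delta-cH(u)+C\int w|u|^q .
\]
Apply Lemma~\ref{pressure} with $\mu=C\delta$, and estimate the cross term $\la u,\psi g\ra$ in $\calV$ by \eqref{holder}. We obtain \eqref{almost} on every subinterval of $[-1,1]$ on which $\calV\le B$, with
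\[
\calG=cH(u),\qquad\kappa=C\delta,\qquad\epsilon=C\delta^{1+\gamma}.
\]
The constants here do not depend on $\delta$.

Take $b=1$ in Lemma~\ref{concave}. For $a\le1$ we have $\Phi(a)\le\delta(\theta^2+Ca+C\delta^\gamma)$. This is less than $B$ for a small $a$ independent of $\delta$, and all small $\delta$. The lemma then provides $t_0\in[-a/2,0]$ at which \eqref{trapped} holds and $H(u(t_0))\lesssim\delta/a^2$. For $\delta$ small in terms of $\eta$, this is the assertion with $r=2R$.
\end{proof}

\subsection{Passing to the next scale.}

\begin{proof}[Proof of Proposition~\ref{step}]
Rescale and translate so that $R=1$ and $t_0=0$. Then $r=N^{-2}$ and $\tau\ge1$. We use the notation of Section 3, and put
\[
Y=V+E_0\le N^{-A_0},\qquad a=N^5,\qquad b=\min(\tau,N^6),\qquad B=N^{12}Y .
\]
We choose $A_0=A_0(d)$ so large that each of the finitely many expressions $N^{O(1)}Y^{\gamma/2}$ arising below is at most $N^{-21}$. Multiplicative constants are absorbed by taking $N_*$ large.

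{\it The initial time.} Let $f_1$ be the extension \eqref{extension} of $u(0)$, and put $f_0=u(0)-f_1$. Then $\|\nabla f_1\|^2\lesssim V$. The function $f_0$ is supported in $\{\rho\le r\}$, and $\|\rho f_0\|\le(1+Cr^2)V^{1/2}$ by \eqref{Hardy}. We have
\[
v(0)=f_0-Pf_0+(f_1-Pf_1),\qquad\|f_1-Pf_1\|\le N^{-1}\|\nabla f_1\| .
\]
Lemma~\ref{linear} and the bound $\phi\le\min(\rho^2,4)$ therefore give
\begin{equation}\label{initial}
\calV(0)\le(1+C/N)V,\qquad Z(0)^2\lesssim V .
\end{equation}
Next write
\[
z(0)-g=P\big(\mathbf 1_{\rho>r}(u(0)-g)\big)+P\big(\mathbf 1_{\rho<r}(u(0)-g)\big)+(Pg-g).
\]
Lemma~\ref{linear} and \eqref{Hardy} yield $\|z(0)-g\|\le\theta+CY^{1/2}$.

{\it Control of the radiation.} Let $J$ be the component of $\{t\in[-a,b]:\calV(t)\le B\}$ containing $0$. By Lemma~\ref{weak}, $\int_J\Lambda\,dt\lesssim N^6$. As long as $Z^2\le B$ on $J$, we have $\omega^2\le2B$ and hence
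\[
\int\calN\,dt\lesssim N^{O(1)}Y^{(1+\gamma)/2}.
\]
By \eqref{first}, \eqref{initial} and continuity, the bound $Z^2\le B$ persists on all of $J$, and there
\begin{equation}\label{onJ}
|Z(t)-Z(0)|\le N^{-20}Y^{1/2},\qquad\omega\calN\le N^{-20}\Lambda Y .
\end{equation}
Also $\|z(t)-z(0)\|\lesssim N^{O(1)}Y^{1/2}$ by \eqref{first}. Therefore
\begin{equation}\label{theta}
\|z(t)-g\|+\calV(t)^{1/2}\le\theta+N^{-1}\qquad\text{on }J .
\end{equation}

{\it Control of the variance.} By \eqref{theta}, the inequality \eqref{second} holds on $J$. In it we have $N^{-32}\calV\le N^{-20}Y$. Since $\|u\|^2_{L^2(1<\rho<3)}\lesssim\omega^2\lesssim B$, Lemma~\ref{pressure} applies with $\mu=CB$, and its term $\mu^\gamma\int H(u)$ can be absorbed. Integrating \eqref{first} and \eqref{second}, and using \eqref{onJ}, we obtain \eqref{almost} on $J$ with
\[
\calG=c\big(H(u)+Z^2\big),\qquad\kappa=CE_0,\qquad\epsilon=N^{-10}Y .
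\]
Since $\Phi(a)\lesssim N^{11}Y$, we have $\Phi(a)<B$, and Lemma~\ref{concave} applies.

For $0\le s\le a$ we have $s+b\le\tau+s$, as well as
\[
1+\frac sb\le\Big(1+\frac1N\Big)\frac{\tau+s}\tau,\qquad\epsilon\Big(1+\frac sb+s\Big)\le\frac VN+E_0 .
\]
Together with \eqref{initial}, this gives $\Phi(s)\le W_1(s)$. Here $W_1$ is defined like $W$, with a fixed constant $C_1\ge1$ in place of $C_0$. In particular
\begin{equation}\label{variance}
\calV(-s)\le W_1(s)\qquad\text{for }0\le s\le a .
\end{equation}

{\it The new time.} Lemma~\ref{concave} also gives $\int_{-a}^0(a+t)\calG\,dt\le W_1(a)$, and $W_1(a)\le16W_1(s)$ for $s\ge a/4$. So there is $s_*\in[a/4,a/2]$ such that
\begin{equation}\label{good}
H(u(-s_*))+Z(-s_*)^2\lesssim N^{-10}W_1(s_*).
\end{equation}
We check the three conditions in $\calS$ at time $-s_*$. First, by \eqref{Hardy}, \eqref{layer}, \eqref{variance} and \eqref{good},
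\[
\|\rho u\|_{L^2(\rho<2)}\le\Big(\calV+C\int w|v|^2\Big)^{1/2}+CZ\le\Big(1+\frac CN\Big)W_1(s_*)^{1/2}.
\]
This is at most $W(s_*)^{1/2}$ if $C_0$ is large. Second, by \eqref{good},
\[
\big(2(2N)^2\big)^4\int_{\rho>2}|\nabla u|^2\le CN^{-2}W_1(s_*)\le W(s_*).
\]
Third, \eqref{theta} gives $\|u-g\|_{L^2(\rho>2)}\le\theta+N^{-1}$.

It remains to prove \eqref{split}. The bound on $v$ follows from \eqref{variance}, and $\|z\|\le\|u\|$ is clear. Since $Y\le W_1(s_*)$, \eqref{onJ} and \eqref{good} give
\[
\|\nabla z(t)\|^2\le Z(t)^2\lesssim N^{-10}W_1(s_*)\le W(s_*)/s_*^2\qquad\text{for all }t\in J .
\]
This completes the proof.
\end{proof}

\begin{thebibliography}{CKSTT}

\bibitem[BW]{BW} J. Bourgain, W. Wang, \emph{Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997), 197--215.

\bibitem[Ca]{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.

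\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008), 767--865.

\bibitem[Do]{Do} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015), 1589--1618.

\bibitem[FMR]{FMR} G. Fibich, F. Merle, P. Rapha\"el, \emph{Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schr\"odinger equation}, Phys. D 220 (2006), 1--13.

\bibitem[Gl]{Gl} R. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977), 1794--1797.

\bibitem[HK]{HK} T. Hmidi, S. Keraani, \emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited}, Int. Math. Res. Not. 2005, no. 46, 2815--2828.

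\bibitem[KT]{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem[KS]{KS} J. Krieger, W. Schlag, \emph{Non-generic blow-up solutions for the critical focusing NLS in 1-D}, J. Eur. Math. Soc. 11 (2009), 1--125.

\bibitem[KK]{KK} B. Kwak, S. Kwon, \emph{A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation}, preprint, arXiv:2602.21968.

\bibitem[MaRa]{MaRa} Y. Martel, P. Rapha\"el, \emph{Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 701--737.

\bibitem[MR1]{MR1} F. Merle, P. Rapha\"el, \emph{The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation}, Ann. of Math. 161 (2005), 157--222.

\bibitem[MR2]{MR2} F. Merle, P. Rapha\"el, \emph{Sharp upper bound on the blow-up rate for the critical nonlinear Schr\"odinger equation}, Geom. Funct. Anal. 13 (2003), 591--642.

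\bibitem[MR3]{MR3} F. Merle, P. Rapha\"el, \emph{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 19 (2006), 37--90.

\bibitem[MR4]{MR4} F. Merle, P. Rapha\"el, \emph{Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation}, Comm. Math. Phys. 253 (2005), 675--704.

\bibitem[MRS1]{MRS1} F. Merle, P. Rapha\"el, J. Szeftel, \emph{The instability of Bourgain--Wang solutions for the $L^2$ critical NLS}, Amer. J. Math. 135 (2013), 967--1017.

\bibitem[MRS2]{MRS2} F. Merle, P. Rapha\"el, J. Szeftel, \emph{On collapsing ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger equation}, Duke Math. J. 163 (2014), 369--431.

\bibitem[NE]{NE} \emph{Finite-time blowup for the focusing mass-critical NLS with negative energy}, preprint, arXiv:2612.38282.

\bibitem[OT]{OT} T. Ogawa, Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations 92 (1991), 317--330.

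\bibitem[Pe]{Pe} G. Perelman, \emph{On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation}, Ann. Henri Poincar\'e 2 (2001), 605--673.

\bibitem[Ra]{Ra} P. Rapha\"el, \emph{Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation}, Math. Ann. 331 (2005), 577--609.

\bibitem[SZ]{SZ} G. Simpson, I. Zwiers, \emph{Vortex collapse for the $L^2$-critical nonlinear Schr\"odinger equation}, J. Math. Phys. 52 (2011), 083503.

\bibitem[Ta]{Ta} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007), 1--53.

\bibitem[We]{We} M. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.

\bibitem[YRZ]{YRZ} K. Yang, S. Roudenko, Y. Zhao, \emph{Blow-up dynamics and spectral property in the $L^2$-critical nonlinear Schr\"odinger equation in high dimensions}, Nonlinearity 31 (2018), 4354--4392.

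\bibitem[Zh]{Zh} L. Zhang, \emph{Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation}, preprint, arXiv:2612.14629.

\end{thebibliography}

\end{document}
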